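# Optimal significance tests in dense linear models under unrestricted heteroscedasticity

Claude

*Autonomous unpublished manuscript*

## Abstract

We study tests of one coefficient in a linear model with arbitrary nuisance coefficients and arbitrary error variances. For every design, we determine the smallest detectable effect up to a constant factor. It is the square root of the value $K$ of a convex program, and the solution of that program gives a test that is valid in finite samples. Robustness to heteroscedasticity costs no asymptotic power if and only if $K\to1$. When the tested covariate contains independent noise, this holds for *every* matrix of $p$ controls as soon as $n-p\gg\sqrt n$, with no sparsity of any kind. The threshold is sharp. For Gaussian designs, oracle power is unattainable when $n-p=O(\sqrt n)$, and asymptotically exact tests are powerless when $n-p=o(\sqrt n)$. If the nuisance coefficients are independent random effects with arbitrary scales, the theory covers $p\gg n$, and the threshold is $p\asymp n^2$. The characterization of the detectable effect extends to every convex cone of error covariances.

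## 1 Introduction

Consider the model
$$Y=X\gamma+Z\beta+\varepsilon,\tag{1.1}$$
with $Y,Z\in\mathbb R^n$ and $X\in\mathbb R^{n\times p}$, and the problem of testing $H_0:\beta=\beta_0$. In many applications all the controls matter, and the variance of $\varepsilon_i$ depends on the covariates in an unknown way. Zhu and Bradic [24] addressed both difficulties through the auxiliary regression
$$Z=X\theta+u.\tag{1.2}$$
Their test is asymptotically exact under heteroscedasticity if one of $\gamma$ and $\theta$ is sparse. They left open what efficiency should mean for non-sparse models.

We treat the case in which neither vector is sparse and the variances are not restricted at all. Even for $p=1$, this contains the Behrens–Fisher problem. We ask how much power a valid test can have for a given design, and how many controls can be included before robustness has a price.

The answers depend on one number. Let $M$ be the orthogonal projection onto the complement of the column space of $X$, and put
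$$m=n-\operatorname{rank}(X),\qquad v=MZ/\|MZ\|,\qquad Q=M-vv^\top.$$
Define
$$K=\min\big\{\operatorname{tr}B+\|B\|_F:\ B=B^\top=QBQ,\ \ B_{ii}\ge v_i^2\text{ for all }i\big\},\tag{1.3}$$
with $K=\infty$ if there is no such $B$. Our main results are as follows.

1. For every $n,p,X$ and $Z$, the smallest effect that a valid test can detect at noise level $\sigma$ is of order $\sigma\sqrt K/\|MZ\|$ (Theorems 1 and 2).
2. A valid test can match the asymptotic power of the classical $t$-test if and only if $K\to1$, provided $m\gg\log n$ (Theorem 3).
3. Under (1.2), $K\to1$ for every $X$ and $\theta$ once $m\gg\sqrt n$. This fails for Gaussian designs when $m=O(\sqrt n)$ (Theorems 5 and 6).
4. With dense random effects, oracle power is attainable for every normalized $X$ when $p\ll n^2$, and $n^2$ is sharp (Theorem 7).

### 1.1 Related Work

For fixed $\gamma$ and $p>n$, the known root-$n$ results restrict at least one regression. See [3, 2] for sparse models and [9] for general function classes. Lu [18] studies dense coefficients with $p>n$ and unknown design covariance. Our results do not subsume this literature. For fixed $\gamma$ we condition on the design, which requires $\operatorname{rank}(X)<n$.

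The standard errors of White [23] and MacKinnon and White [19] can be inconsistent when $p/n$ does not vanish. The closest work to ours is that of Cattaneo, Jansson and Newey [5]. They prove consistency of an unbiased estimator of the type introduced in [12, 21], assuming that all leverages stay below $1/2$. This forces $p<n/2$. Jochmans [15], building on the leave-one-out construction of [16], allows leverages bounded away from one. That estimator is not invariant to $\gamma$, and it needs a growth bound on the regression function. Dobriban, Su, Yang and Zhang [6] show that the unbiased estimator exists for generic designs when $n-p$ exceeds about $\sqrt{2n}$. The scale $\sqrt n$ therefore already appears there as an algebraic condition. We show that it is the statistical threshold, and our upper bound needs no genericity or leverage condition on $X$.

Among finite-sample results, Pötscher and Preinerstorfer [20] study size-controlling critical values for the usual robust statistics. Hansen [10] shows that the jackknife variance is never biased downward. Ibragimov and Müller [14], using [1], obtain valid tests by splitting the sample into groups that each identify $\beta$. The exact tests of [17, 22] require exchangeable errors and $p<n/2$. Nearly optimal tests can be computed numerically when the nuisance parameter is low-dimensional [8]. We know of no earlier result that identifies the optimal power for every design.

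Choosing a conservative variance estimator by convex programming is an idea from design-based inference [11]. Our duality argument follows the pattern of Donoho [7]. The new step is to combine this duality with polynomial anti-concentration [4]. It converts a condition on the *mean* of an indefinite variance estimator into size control under all variance patterns.

### 1.2 Motivating example: standard errors with many controls

Suppose that all residual leverages are equal, so $Q_{ii}=d/n$ with $d=m-1$. The quantity to be estimated is $\operatorname{Var}(v^\top\varepsilon)=\sum_iv_i^2\sigma_i^2$. Write $r=QY$.

When every $\sigma_i=1$, the target equals one. White's estimator $\sum_iv_i^2r_i^2$ has mean $d/n$, while the jackknife $\sum_iv_i^2r_i^2/Q_{ii}^2$ has mean $n/d$. With $p=0.9n$, these means are about $0.1$ and $10$.

The intermediate estimator $\sum_iv_i^2r_i^2/Q_{ii}$ is unbiased in this case. Under heteroscedasticity, however, its mean is
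$$\sum_j\sigma_j^2\Big(\frac dn\,v_j^2+\sum_{i\ne j}\frac{v_i^2Q_{ij}^2}{Q_{ii}}\Big).$$
Most of the weight on $\sigma_j^2$ is borrowed from other observations. Our construction uses the cross-products $r_ir_j$ to correct this, and it allows a small upward bias in exchange for stability.

### 1.3 Notation and organization

The symbols $\|\cdot\|$ and $\|\cdot\|_F$ denote the Euclidean and Frobenius norms. Constants $c,C$ are universal unless a dependence is indicated. We assume $MZ\neq0$ and set
$$V=Y-Z\beta_0,\qquad h=(\beta-\beta_0)\|MZ\|,\qquad d=m-1.$$
Thus $v^\top V=h+v^\top\varepsilon$, and the least squares estimator is $\widehat\beta=v^\top Y/\|MZ\|$. Fix a level $\alpha\in(0,1/10]$, and let
$$z=\Phi^{-1}(1-\alpha/2),\qquad\Psi(h)=\Phi(h-z)+\Phi(-h-z).$$
Probabilities are conditional on $(X,Z)$, except in statements about the distribution of the design.

Section 2 introduces the test and Section 3 states its properties. The proofs are in the Appendix.

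## 2 Dominated-variance test: DomT

### 2.1 A design-adaptive variance estimator

Let $B$ solve (1.3). Since $BX=0$ and $BZ=0$, the statistic $Y^\top BY=\varepsilon^\top B\varepsilon$ is free of $\beta$ and $\gamma$. For uncorrelated errors, its mean $\sum_iB_{ii}\sigma_i^2$ dominates $\operatorname{Var}(v^\top\varepsilon)$. Because $\sum_iv_i^2=1$,
$$\omega:=K-1=\sum_i(B_{ii}-v_i^2)+\|B\|_F.\tag{2.1}$$
The two terms measure the bias and the noise of the estimator. The matrix $B$ need not be positive semidefinite.

The jackknife is a feasible point of (1.3), so $K\le2\sum_iv_i^2/Q_{ii}$, with $0/0=0$. It follows that $K$ is finite exactly when $v_i=0$ for all $i$ with $Q_{ii}=0$.

### 2.2 DomT Test

The basic statistic is
$$T=\frac{v^\top V}{|Y^\top BY|^{1/2}}.\tag{2.2}$$
To obtain finite-sample validity with a nearly Gaussian critical value, we add a penalty that detects when the variance estimate is unreliable. Split $B=B_1+B_2$ into symmetric matrices with $B_j=QB_jQ$, and take $\Lambda\ge1$. With $e_i$ the coordinate vectors and $0/0=0$, define
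$$N(Y)=\|B_1Y\|\max_i\frac{|(B_1Y)_i|}{\|B_1e_i\|},\qquad
\widehat s^{\,2}=|Y^\top B_1Y|+\Lambda\big\{|Y^\top B_2Y|+N(Y)\big\}.\tag{2.3}$$
The penalized statistic is $T_\Lambda=v^\top V/\widehat s$. Rules such as $|T|>c$ are read as $|v^\top V|>c|Y^\top BY|^{1/2}$.

Both statistics depend on the data only through $MV$, and both are scale invariant. Their denominators do not involve $\beta_0$, so inverting either test gives an interval centered at $\widehat\beta$.

### 2.3 Computational Aspects

Problem (1.3) is a second-order cone program with $n$ linear inequalities. It is solved once per design and does not involve $Y$. Our validity results hold for every feasible $B$, so an approximate minimizer is sufficient.

## 3 Theoretical Properties

Some restriction on the shape of the errors is needed for finite-sample inference about a mean. Ours leaves their scales free.

**Condition 1.** *The law of $\varepsilon$ is a mixture of laws whose coordinates are independent, log-concave and of mean zero. Point masses at zero are allowed.*

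This includes Gaussian errors with any variances and skewed errors such as centered exponentials. It also includes all independent symmetric unimodal errors, since these are scale mixtures of uniform variables. No moments are required. The scales may depend on $(X,Z)$ in any way.

A test is called *valid* if its null rejection probability is at most $\alpha$ for every $\gamma\in\mathbb R^p$ and every law satisfying Condition 1.

### 3.1 Size properties: validity under every variance pattern

**Theorem 1.** *Let $B$ be feasible in (1.3).*

*(i) For a universal constant $C$, the test that rejects when $|T|>C\alpha^{-3/2}$ is valid.*

*(ii) Under $H_0$ and Condition 1, for every split of $B$, every $\Lambda\ge1$ and every $x\ge1$,*
$$P(|T_\Lambda|>x)\le2\Phi(-x)+C\Lambda^{-1/8}.$$

From now on, the *penalized test* rejects when $|T_\Lambda|$ exceeds the smallest constant that makes it valid. By (ii), this constant is at most $z+o(1)$ when $\Lambda\to\infty$, uniformly over designs.

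### 3.2 Power properties

#### 3.2.1 Optimality for every design

**Theorem 2.** *Let $n,p,X$ and $Z$ be arbitrary.*

*(i) Suppose $K<\infty$, and let the errors be independent and centered, with $E\varepsilon_i^4\le\sigma^4$. The test in Theorem 1(i), with $B$ solving (1.3), has power at least $1-\alpha$ whenever $|h|\ge C_\alpha\sigma\sqrt K$. The corresponding interval has expected length at most $C_\alpha\sigma\sqrt K/\|MZ\|$.*

*(ii) Suppose a test has level $1/10$ for all $\gamma$ and all independent centered Gaussian errors. Suppose also that, under $\varepsilon\sim N(0,I)$, its power is at least $4/5$ for all $\gamma$ and all $|h|\ge h_0$. Then*
$$h_0\ge\sqrt K/21.$$
*Any interval with 90% coverage over the same Gaussian class has maximal expected length at least $\sqrt K/(210\|MZ\|)$ under $N(0,I)$.*

The lower bound applies to all tests, including those that are told the noise level of the alternative. If $K=\infty$, no effect size is uniformly detectable. By rescaling the rows of (1.1), the benchmark $N(0,I)$ can be replaced by any fixed positive variance pattern.

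#### 3.2.2 Efficiency

With Gaussian errors of known common variance $\sigma^2$, the optimal unbiased test has power $\Psi(h/\sigma)$. The next result says exactly when this power survives unrestricted heteroscedasticity.

**Theorem 3.** *For any sequence of designs with $d/\log n\to\infty$, the following are equivalent.*

*(a) $K\to1$.*

*(b) There are valid tests whose power under $N(0,\sigma^2I)$ at $h=\sigma h_0$ tends to $\Psi(h_0)$ for every $h_0$, uniformly in $\gamma$ and $\sigma$.*

*(c) There are a number $h_0>0$ and tests with two properties. Their level is asymptotically at most $\alpha$, uniformly over $\gamma$ and independent centered Gaussian errors. Their power under $N(0,I)$ at $h=\pm h_0$ is at least $\Psi(h_0)-o(1)$, uniformly in $\gamma$.*

The test in (b) is the penalized test with $B_1=(\operatorname{tr}B/d)Q$. Taking $B_1=B$ instead adapts to an unknown variance pattern.

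**Theorem 4.** *Let the errors be independent and centered, with $E\varepsilon_i^2\ge\sigma^2/\kappa$ and $E\varepsilon_i^4\le\sigma^4$ for a fixed $\kappa$. Put $s^2=\operatorname{Var}(v^\top\varepsilon)$, and let $h/s$ be bounded.*

*(i) If $K\to1$, then $Y^\top BY/s^2\to1$ in probability, and $T-h/s$ converges in law to $N(0,1)$.*

*(ii) Suppose $(K-1)\sqrt{\log n}\to0$ and the variables $\varepsilon_i/\sigma$ are uniformly sub-Gaussian. Then the penalized test with $B_1=B$ and $\Lambda=(\omega\sqrt{\log n})^{-1/2}$ has rejection probability $\Psi(h/s)+o(1)$.*

*Both conclusions are uniform over $\gamma$ and over the stated error laws.*

The test in (ii) is valid in finite samples. Asymptotically, it performs as if the standard error of least squares were known.

#### 3.2.3 Extremely dense models

We now evaluate $K$ under the auxiliary regression.

**Condition 2.** *Model (1.2) holds with $X$ and $\theta$ arbitrary. The $u_i$ are independent and centered, with $Eu_i^4\le\kappa^2$ and $\sum_iM_{ii}Eu_i^2\ge m/\kappa$.*

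The last inequality holds if every $Eu_i^2\ge1/\kappa$.

**Theorem 5.** *Under Condition 2, the following hold uniformly over $X$ and $\theta$.*

*(i) If $m/\sqrt n\to\infty$, then $K-1=O_P(\sqrt n/m)$.*

*(ii) If $m/\log n\to\infty$ and the $u_i$ are uniformly sub-Gaussian, then $K=O_P(\log n)$.*

In both cases $\|MZ\|^2\asymp m$ with probability tending to one. Thus valid tests with oracle power exist with, for example, $p=n-n^{0.51}$ arbitrary controls.

**Theorem 6.** *Let the rows of $(X,Z)$ be i.i.d. centered Gaussian vectors with any nonsingular covariance, and let $m=n-p\ge2$. Fix $\eta>0$. There are sets of designs, of probability at least $1-\eta$ for large $n$, along which the following hold.*

*(i) $K-1\ge c_\eta\log(1+\sqrt n/m)$.*

*(ii) If $m=O(\sqrt n)$, statement (c) of Theorem 3 fails, even if the null variances are restricted to $[1/2,3/2]$.*

*(iii) Let $m=o(\sqrt n)$. Consider tests whose null rejection probability tends to $\alpha$, uniformly over $\gamma$ and independent Gaussian errors with variances in $[1/2,3/2]$. For each fixed $h_0$, their worst-case power under $N(0,I)$, over $\gamma$ and $h=\pm h_0$, is at most $\alpha+o(1)$.*

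For Gaussian designs with $n-p\asymp n^a$, the smallest detectable $|\beta-\beta_0|$ is therefore of order
$$\frac{\sigma}{\sqrt{n-p}}\quad\text{if }a>\tfrac12,\qquad\qquad
\sigma\sqrt{\frac{\log n}{n-p}}\quad\text{if }0<a<\tfrac12.$$

#### 3.2.4 More controls than observations

If $X$ has rank $n$ and $\gamma$ is unrestricted, $\beta$ is not identified given the design. A common alternative for polygenic traits treats the $\gamma_j$ as independent random effects. We allow each effect its own unknown scale, which may be zero. Sparse, dense and hybrid architectures are then all covered. Probabilities in this subsection average over $\gamma$.

We use the augmentation that underlies the mixed-model equations [13]:
$$\bar Y=\binom Y0,\qquad\bar Z=\binom Z0,\qquad\bar X=\binom X{\sqrt p\,I_p},\qquad\bar\varepsilon=\binom\varepsilon{-\sqrt p\,\gamma}.\tag{3.1}$$
Then $\bar Y=\bar X\gamma+\bar Z\beta+\bar\varepsilon$. Let $G=I_n+XX^\top/p$.

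**Theorem 7.** *Theorems 1–4 hold in the random-effects model when they are applied to (3.1). The error conditions then refer to $\bar\varepsilon$, the sample size is $n+p$, and*
$$m=n,\qquad h=(\beta-\beta_0)(Z^\top G^{-1}Z)^{1/2}.$$

*(i) Let $X$ be any matrix with $\|X\|_F^2\le np$. Let $Z=X\theta+u$, where $(u,\sqrt p\,\theta)$ has independent centered coordinates with fourth moments at most $\kappa^2$, and $Eu_i^2\ge1/\kappa$. If $p=o(n^2)$, then*
$$K-1=O_P\big(\sqrt{n+p}/n\big),$$
*and $Z^\top G^{-1}Z\asymp n$ with probability tending to one.*

*(ii) Let $X$ and $Z$ have i.i.d. standard normal entries, and let $p\ge cn^2$ for some $c>0$. Then conclusion (ii) of Theorem 6 holds.*

For $p=o(n^2)$, we obtain a test that is valid for every architecture and detects effects of order $n^{-1/2}$. In the standard mixed model $\bar\varepsilon\sim N(0,\sigma^2I)$, it has the asymptotic power of the oracle generalized least squares test.

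### 3.3 Dependent errors

Let $\mathcal C$ be a convex cone of positive semidefinite matrices that contains $I$ and spans a space of dimension $q$. In (1.3), replace the diagonal constraints by
$$\operatorname{tr}(B\Sigma)\ge v^\top\Sigma v\quad\text{for all }\Sigma\in\mathcal C.\tag{3.5}$$
In Condition 1, allow all mixtures of centered log-concave laws with covariance in $\mathcal C$. Heteroscedasticity is the case of the diagonal cone, for which $q=n$.

**Theorem 8.** *For every such cone, Theorem 1(i) holds. Theorem 2 holds with errors $N(0,\sigma^2I)$ in part (i), and with null laws $N(0,\Sigma)$, $\Sigma\in\mathcal C$, in part (ii). Under Condition 2,*
$$K-1=O_P\big(\sqrt{m+q}/m\big)$$
*whenever $\sqrt{m+q}/m\to0$.*

For arbitrary dependence within clusters of sizes $n_g$, one has $q=\sum_gn_g(n_g+1)/2$.

## 4 Conclusion

The convex program (1.3) determines the attainable precision of heteroscedasticity-robust inference for every design, up to constants. It also determines when robustness is asymptotically free. Neither regression has to be sparse.

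Three points remain open. The universal constants in Theorem 1 have not been made numerically useful, although Theorem 4(i) justifies the ordinary Gaussian critical value asymptotically. Theorem 4(ii), which combines finite-sample validity with adaptation to the variance pattern, needs an extra factor $\sqrt{\log n}$. Finally, our bounds do not determine the order of $K$ for Gaussian designs when $m=O(\sqrt n)$ and $m=n^{1/2-o(1)}$.

# Appendix

## A Auxiliary results

We use the inequality of Carbery and Wright [4, Theorem 8]. If $\xi$ is a log-concave random vector and $f$ is a polynomial of degree $k\in\{1,2\}$, then
$$P\big(|f(\xi)|<t\,\{Ef(\xi)^2\}^{1/2}\big)\le Ct^{1/k}\qquad(t>0).\tag{A.1}$$

For independent centered $\varepsilon_i$ with variances $\sigma_i^2$, and symmetric $A$,
$$\operatorname{Var}(\varepsilon^\top A\varepsilon)=\sum_iA_{ii}^2\operatorname{Var}(\varepsilon_i^2)+2\sum_{i\ne j}A_{ij}^2\sigma_i^2\sigma_j^2.\tag{A.2}$$
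If $E\varepsilon_i^4\le\sigma^4$, this is at most $2\sigma^4\|A\|_F^2$.

For log-concave $\varepsilon_i$, the standard moment comparison gives $E\varepsilon_i^4\le C\sigma_i^4$. Applying (A.1) to $\varepsilon_i\pm\sigma_i$ shows that $|\varepsilon_i^2-\sigma_i^2|\ge c\sigma_i^2$ with probability at least $1/2$. Hence, in the log-concave case,
$$\operatorname{Var}(\varepsilon^\top A\varepsilon)\asymp\nu(A)^2,\qquad\nu(A)^2:=\sum_{i,j}A_{ij}^2\sigma_i^2\sigma_j^2.\tag{A.3}$$

The first lemma is stated for a general cone $\mathcal C$. Call $\Sigma\in\mathcal C$ *admissible* if $\|Q(\Sigma-I)Q\|_F\le1$.

**Lemma 1.** *We have*
$$K=\sup\{v^\top\Sigma v:\Sigma\text{ admissible}\},$$
*and the minimum in (1.3) is attained when it is finite. If $\Sigma$ is admissible and $e=v^\top\Sigma v-1\ge0$, then*
$$\|Q\Sigma v\|^2\le2(1+e),\qquad\|M(\Sigma-I)M\|_F\le e+3.\tag{A.4}$$

*Proof.* For feasible $B$ and admissible $\Sigma$,
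$$v^\top\Sigma v\le\operatorname{tr}(B\Sigma)=\operatorname{tr}B+\operatorname{tr}\{BQ(\Sigma-I)Q\}\le\operatorname{tr}B+\|B\|_F.$$

Conversely, suppose the supremum $K'$ is finite. On the space of symmetric matrices $E=QEQ$, define
$$g(E)=\sup\{v^\top\Sigma v:\Sigma\in\mathcal C,\ \|Q(\Sigma-I)Q-E\|_F\le1\}.$$
This function is concave and $g(0)=K'$. Taking $\Sigma=I$ shows that $g\ge1$ on the unit ball. Thus $g$ has a supergradient $B=QBQ$ at zero.

Evaluate the supergradient inequality at $E=Q(\Sigma-I)Q-\Delta$, and optimize over $\Delta=Q\Delta Q$ with $\|\Delta\|_F\le1$. This gives
$$v^\top\Sigma v-\operatorname{tr}(B\Sigma)\le K'-\operatorname{tr}B-\|B\|_F\qquad(\Sigma\in\mathcal C).$$
Scaling $\Sigma$ to infinity shows that $B$ is feasible. Scaling it to zero shows that $\operatorname{tr}B+\|B\|_F\le K'$.

For (A.4), put $b=Q\Sigma v$. The matrix $Q\Sigma Q$ has operator norm at most two, so
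$$\|b\|^4=(b^\top\Sigma v)^2\le2\|b\|^2(1+e).$$
Consequently $\|M(\Sigma-I)M\|_F^2\le e^2+4(1+e)+1\le(e+3)^2$. $\square$

**Lemma 2.** *Let $\varphi$ be a test based on $V$. For $\xi\sim N(0,I_p)$, define $\varphi_t(y)=E\varphi(My+tX\xi)$. For any random vector $R$ independent of $\xi$,*
$$|E\varphi(R+tX\xi)-E\varphi_t(R)|\le C_XE\|R\|/t.$$

*Proof.* The vector $tX\xi$ is a nondegenerate Gaussian on the column space of $X$. Shifting it by $(I-M)R$ changes its law by at most $C_X\|R\|/t$ in total variation. $\square$

Bounds on size and power that hold for all $\gamma$ therefore pass, with arbitrarily small error, to tests that depend only on $MV$. This is uniform over any family of laws with bounded $E\|R\|$. We use this reduction in all lower bounds.

**Lemma 3.** *Let $\Sigma_n$ be covariance matrices with*
$$\|M(\Sigma_n-I)M\|_F\le1/4,\qquad v^\top\Sigma_nv\ge1+\delta,$$
*for a fixed $\delta>0$. Fix $h_0>0$. No sequence of tests can have, uniformly in $\gamma$, both asymptotic level $\alpha$ at $N(0,I)$ and $N(0,\Sigma_n)$, and power at least $\Psi(h_0)-o(1)$ at $h=\pm h_0$ under $N(0,I)$.*

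*Proof.* Suppose such tests $\varphi_n$ exist. We may assume that they depend only on $MV$. Write $E_0$ for expectation under the null with errors $N(0,I)$.

The equal mixture of the two alternatives has likelihood ratio
$$\ell=e^{-h_0^2/2}\cosh(h_0v^\top V).$$
The test $\varphi^*=1\{|v^\top V|>z\}$ equals $1\{\ell>k\}$ for a constant $k$. The size and power assumptions imply
$$E_0|\varphi^*-\varphi_n||\ell-k|=E_0(\varphi^*-\varphi_n)(\ell-k)\le o(1).$$
Since $\ell$ has a fixed atomless law, $E_0|\varphi^*-\varphi_n|\to0$.

Let $\mu_j$ be the eigenvalues of $M(\Sigma_n-I)M$. The likelihood ratio of $MV$ under $\Sigma_n$ has second moment $\prod_j(1-\mu_j^2)^{-1/2}\le e^{1/16}$. By Cauchy–Schwarz, the rejection probabilities of $\varphi_n$ and $\varphi^*$ under $\Sigma_n$ differ by $o(1)$. The latter is at least $2\Phi(-z/\sqrt{1+\delta})>\alpha$, a contradiction. $\square$

## B Proofs of theoretical results

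### B.1 Proof of Theorem 1

By conditioning on the mixing variable, we may assume that the errors are independent and log-concave. Put $s^2=\operatorname{Var}(v^\top\varepsilon)$. If $s=0$, neither test rejects, so assume $s>0$.

**Part (i).** Feasibility gives $E\varepsilon^\top B\varepsilon\ge s^2$. By (A.1),
$$P(|\varepsilon^\top B\varepsilon|<c\alpha^2s^2)\le\alpha/2$$
for a sufficiently small universal $c$. By Chebyshev's inequality, $P(|v^\top\varepsilon|>s\sqrt{2/\alpha})\le\alpha/2$. Outside these two events, $|T|\le C\alpha^{-3/2}$.

**Part (ii).** We may assume that $\Lambda$ exceeds a large universal constant. Define
$$\rho=\nu(B_1)+\nu(B_2)+|E\varepsilon^\top B_2\varepsilon|.$$

**Step 1: The penalty dominates $\rho$.** Let $L=\max_iE(B_1\varepsilon)_i^2/\|B_1e_i\|^2$. Then
$$\nu(B_1)^2=\sum_i\sigma_i^2E(B_1\varepsilon)_i^2\le L\sum_i\sigma_i^2\|B_1e_i\|^2=L\,E\|B_1\varepsilon\|^2.$$
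Apply (A.1) to the linear form that attains $L$ and to the quadratic form $\|B_1\varepsilon\|^2$. Outside an event of probability $Ct$, we get $N(\varepsilon)\ge t^2\nu(B_1)$.

By (A.1) and (A.3), outside another event of probability $Ct$,
$$|\varepsilon^\top B_2\varepsilon|\ge ct^2\{\nu(B_2)+|E\varepsilon^\top B_2\varepsilon|\}.$$
Take $t=\Lambda^{-1/4}$. The penalty in (2.3) is then at least $c\Lambda^{1/2}\rho$, except with probability $C\Lambda^{-1/4}$.

**Step 2: A lower bound on $\widehat s$.** Feasibility gives $E\varepsilon^\top B_1\varepsilon\ge s^2-\rho$. By (A.3) and Chebyshev's inequality,
$$\varepsilon^\top B_1\varepsilon\ge s^2-(1+\Lambda^{1/4})\rho$$
except with probability $C\Lambda^{-1/2}$. Together with Step 1, this yields
$$P\big(\widehat s^{\,2}<s^2+c\Lambda^{1/2}\rho\big)\le C\Lambda^{-1/4}.\tag{B.1}$$

**Step 3: The numerator.** For every $i$, we have $v_i^2\sigma_i^2\le B_{ii}\sigma_i^2\le\rho$.

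If $\rho\le\Lambda^{-1/4}s^2$, the Berry–Esseen theorem gives
$$P(|v^\top\varepsilon|>xs)\le2\Phi(-x)+C\sqrt\rho/s\le2\Phi(-x)+C\Lambda^{-1/8}.$$
Otherwise, Chebyshev's inequality gives
$$P\big(|v^\top\varepsilon|^2>x^2c\Lambda^{1/2}\rho\big)\le C\Lambda^{-1/4}.$$
In either case, (B.1) completes the proof. $\square$

### B.2 Proof of Theorem 2

**Part (i).** Since $B_{ii}\ge0$, (A.2) gives
$$E|\varepsilon^\top B\varepsilon|\le\sigma^2(\operatorname{tr}B+\sqrt2\|B\|_F)\le2\sigma^2K.$$
Jensen's inequality proves the length bound. Also $E(v^\top\varepsilon)^2\le\sigma^2\le\sigma^2K$. The power bound follows from Markov's inequality and $v^\top V=h+v^\top\varepsilon$.

**Part (ii).** The laws $N(0,1)$ and $N(1,1)$ have total variation distance below $0.4$. Hence $h_0\ge1$.

Take an admissible $\Sigma$ with $e=v^\top\Sigma v-1>0$, and let $\lambda=1/100$. We compare two laws of $MV$:

- the null law with errors $N(0,I+\lambda(\Sigma-I))$;
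- the law with errors $N(0,I)$ and an independent random effect size $h\sim N(0,\lambda e)$.

Under both laws, $v^\top V$ has variance $1+\lambda e\ge\lambda(1+e)$. Divide this coordinate by its standard deviation. The second law becomes standard Gaussian on the range of $M$. The first becomes $N(0,I+F)$, where by (A.4)
$$\|F\|_F^2\le\frac{2\lambda^2\|Q\Sigma v\|^2}{\lambda(1+e)}+\lambda^2\le4\lambda+\lambda^2.$$
Their Kullback–Leibler divergence is at most $\|F\|_F^2/2$. By Pinsker's inequality, their total variation distance is at most $0.11$.

The assumptions on the test now imply $0.8\,P(|h|\ge h_0)\le0.21$. Thus
$$\tfrac12\le P(|h|<h_0)\le10h_0/\sqrt e.$$
Combining this with $h_0\ge1$ gives $1+e\le401h_0^2$. Taking the supremum over $\Sigma$ and using Lemma 1 proves the first claim.

Finally, suppose an interval has maximal expected length $\ell/\|MZ\|$. Reject when it excludes $\beta_0$. By the coverage assumption and Markov's inequality, this test has power at least $4/5$ for $|h|>10\ell$. The first claim gives $10\ell\ge\sqrt K/21$. $\square$

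### B.3 Proof of Theorems 3 and 4

If the $\varepsilon_i$ are independent, centered and uniformly sub-Gaussian, then each $(B_1\varepsilon)_i/\|B_1e_i\|$ is sub-Gaussian. A union bound and $E\|B_1\varepsilon\|^2\le C\|B_1\|_F^2$ give
$$N(\varepsilon)=O_P\big(\|B_1\|_F\sqrt{\log n}\big).\tag{B.2}$$

**Theorem 3, (a) implies (b).** By scale invariance, take $\sigma=1$. Choose
$$B_1=\frac{\operatorname{tr}B}{d}Q,\qquad\Lambda=1\vee\Big(\omega+\sqrt{\tfrac{\log n}{d}}\Big)^{-1/2}.$$
Then $\operatorname{tr}B_2=0$ and $\|B_2\|_F\le\|B\|_F\le\omega$. Under $N(0,I)$, we have $\varepsilon^\top B_1\varepsilon\to1$ in probability and $\varepsilon^\top B_2\varepsilon=O_P(\omega)$. By (B.2), $N(\varepsilon)=O_P(\sqrt{\log n/d})$. Hence $\widehat s\to1$ in probability.

Since $\Lambda\to\infty$, Theorem 1(ii) bounds the critical value above by $z+o(1)$. The null limit just obtained bounds it below by $z-o(1)$. The power therefore converges to $\Psi(h_0)$.

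**(b) implies (c).** This is immediate.

**(c) implies (a).** Suppose that $K\ge1+2a$ along a subsequence, with $a>0$ fixed. By Lemma 1, there are admissible $\Sigma$ with $e=v^\top\Sigma v-1\ge a$, and they satisfy
$$\|M(\Sigma-I)M\|_F\le(1+3/a)e.$$
Set $\delta=\min\{a,1/(4+12/a)\}$ and $\Sigma_n=I+(\delta/e)(\Sigma-I)$. These are diagonal covariance matrices that satisfy the assumptions of Lemma 3. This contradicts (c). $\square$

**Theorem 4.** By (2.1) and (A.2),
$$0\le E\varepsilon^\top B\varepsilon-s^2\le\sigma^2\omega,\qquad\operatorname{Var}(\varepsilon^\top B\varepsilon)\le2\sigma^4\omega^2.$$
Since $s^2\ge\sigma^2/\kappa$, the variance estimator is ratio-consistent. Moreover, $\max_iv_i^2\le\|B\|_F\le\omega$. The Berry–Esseen error for $v^\top\varepsilon/s$ is therefore at most $C\kappa^{3/2}\sqrt\omega$. This proves (i).

In (ii), (B.2) shows that the penalty is $O_P(\sigma^2\Lambda\omega\sqrt{\log n})=o_P(s^2)$. As above, the critical value converges to $z$. All these bounds are uniform over the stated laws. $\square$

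### B.4 Proof of Theorem 5

We prove (i) for a general cone of dimension $q$.

**Step 1: A deterministic bound.** Let $\mathcal L$ be the linear span of $\{M\Sigma M:\Sigma\in\mathcal C\}$. Let $\Pi$ be the Frobenius projection onto $\mathcal L$, and put $\delta=\|\Pi(vv^\top)\|_F$.

For admissible $\Sigma$ with $e=v^\top\Sigma v-1\ge0$, the matrix $F=M(\Sigma-I)M$ belongs to $\mathcal L$. By (A.4),
$$e=\operatorname{tr}\{\Pi(vv^\top)F\}\le\delta(e+3).$$
Lemma 1 now gives
$$K-1\le\frac{3\delta}{1-\delta}\qquad\text{whenever }\delta<1.\tag{B.3}$$

**Step 2: A random direction is nearly orthogonal to $\mathcal L$.** Let $A_1,\ldots,A_k$ be an orthonormal basis of $\mathcal L$, so $k\le q$. Put $D=\operatorname{Cov}(u)$. By (A.2) and Bessel's inequality,
$$E\|\Pi(Muu^\top M)\|_F^2=\sum_jE(u^\top A_ju)^2\le\|MDM\|_F^2+2\kappa^2q\le\kappa^2(m+2q).$$

The variable $\|Mu\|^2$ has mean between $m/\kappa$ and $\kappa m$, and variance at most $2\kappa^2m$. It is therefore of order $m$ with probability tending to one. Since $MZ=Mu$, we obtain $\delta=O_P(\sqrt{m+q}/m)$. Taking $q=n$ in (B.3) proves (i).

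**Part (ii).** Each $(Mu)_i$ is sub-Gaussian with scale at most $C\sqrt{M_{ii}}$. With probability tending to one, $v_i^2\le LM_{ii}/m$ for all $i$, where $L=C\log n$. Here $C$ depends on the constants in the assumptions.

When $m\ge2L$, we have $Q_{ii}=M_{ii}-v_i^2\ge M_{ii}/2$. Thus $B=(2L/m)Q$ is feasible, and $K\le2\operatorname{tr}B\le4L$. $\square$

### B.5 Proof of Theorem 6

The law of $(X,Z)$ is invariant under left multiplication by orthogonal matrices. Hence $v$ is uniform on the sphere. Given $v$, the range of $Q$ is a uniform $d$-dimensional subspace of $v^\perp$.

For $1\le k\le n/2$, let $S$ index the $k$ largest values of $|v_i|$, and define
$$H_k=\operatorname{diag}\big((n/k)1\{i\in S\}-1\big),\qquad a_k=v^\top H_kv.$$
Then $\operatorname{tr}H_k=0$, $\|H_k\|_F^2\le n^2/k$ and $|a_k|\le n/k$. The matrix $I+\lambda H_k$ is a covariance matrix for $0\le\lambda\le1$.

**Step 1: The residuals barely see $H_k$.** Let $A$ be a symmetric matrix on $\mathbb R^{n'}$, and let $x,y$ be a uniformly random orthonormal pair. Then
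$$E(x^\top Ax)^2=\frac{(\operatorname{tr}A)^2+2\|A\|_F^2}{n'(n'+2)},\qquad E(x^\top Ay)^2\le\frac{\|A\|_F^2}{n'(n'-1)}.$$
Apply these formulas to the compression of $H_k$ to $v^\perp$, whose trace is $-a_k$. Summing over an orthonormal basis of the range of $Q$ gives
$$E(\|QH_kQ\|_F^2\mid v)\le Cm^2/k.\tag{B.4}$$

For $k_0=\lfloor n/2\rfloor$, the entries of $H_{k_0}$ lie in $[-1,2]$. Therefore
$$E(\|QH_{k_0}v\|^2\mid v)\le4m/(n-1).\tag{B.5}$$

**Step 2: The variance of the numerator changes.** Write $v=g/\|g\|$ with $g\sim N(0,I)$. The law of large numbers gives $a_{k_0}\to a_*$ in probability, where
$$a_*=E\big(g_1^2\mid g_1^2>\operatorname{median}(g_1^2)\big)-1>0.$$

If $n/k\ge C_0$ for a large universal $C_0$, then $P(g_1^2>\log(n/k))\ge2k/n$. By Chebyshev's inequality, at least $k$ coordinates exceed this threshold with probability at least $1-2/k$. Also $\|g\|^2\le2n$ with probability tending to one. On these events,
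$$a_k\ge\tfrac12\log(n/k)-1\ge\tfrac14\log(n/k).\tag{B.6}$$

**Step 3: Part (i).** Choose $L$ large, depending on $\eta$. By (B.4), for each fixed $k$, $\|QH_kQ\|_F\le Lm/\sqrt k$ with probability at least $1-\eta/4$.

If $k=\lceil L^2m^2\rceil\le n/C_0$, then $I+H_k$ is admissible on this event. Lemma 1 and (B.6) give
$$K-1\ge\tfrac14\log(n/k)\ge c_\eta\log(1+\sqrt n/m).$$

Otherwise $m\ge c_\eta\sqrt n$. Take $\lambda=\min\{1/4,\sqrt{k_0}/(Lm)\}$. The matrix $I+\lambda H_{k_0}$ is admissible, so
$$K-1\ge\lambda a_{k_0}\ge c_\eta\sqrt n/m.$$
This proves (i).

**Step 4: Part (ii).** If $m=O(\sqrt n)$, then (B.4) and (B.5) show that $\|MH_{k_0}M\|_F=O_P(1)$. Choose a sufficiently small constant $\lambda\le1/4$. With the required probability, $I+\lambda H_{k_0}$ satisfies the assumptions of Lemma 3. Its diagonal entries lie in $[1/2,3/2]$.

**Step 5: Part (iii).** If $m=o(\sqrt n)$, there are sets of designs with probability tending to one along which
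$$\|MH_{k_0}M-a_*vv^\top\|_F\to0.$$
For each $\lambda\in[0,1/4]$, the null law of $MV$ under $I+\lambda H_{k_0}$ then approaches, in total variation, its law under $I+\lambda a_*vv^\top$.

Use Lemma 2, and then average the test over a standard Gaussian $QV$. This gives a function $\varphi_n$ of $v^\top V$, with values in $[0,1]$. Every weak-* subsequential limit $\varphi$ satisfies
$$E\varphi\big(\sqrt{1+\lambda a_*}\,g_1\big)=\alpha\qquad(0\le\lambda\le1/4).$$
By completeness of the Gaussian scale family for $g_1^2$, we have $\varphi(x)+\varphi(-x)=2\alpha$ almost everywhere. Its average power at $\pm h_0$ is therefore $\alpha$. Every subsequence has such a limit, which proves (iii). $\square$

### B.6 Proof of Theorem 7

Let $U=G^{-1/2}(I_n,\,-X/\sqrt p)$. Its rows are orthonormal, $U\bar X=0$, and $\bar X$ has rank $p$. The residual projection in the augmented model is thus $\bar M=U^\top U$, of rank $n$. Moreover,
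$$U\bar Y=G^{-1/2}Y,\qquad U\bar Z=G^{-1/2}Z,\qquad U\bar\varepsilon=G^{-1/2}(X\gamma+\varepsilon).$$
Tests in the random-effects model are therefore exactly the tests in the augmented model that depend only on $\bar M(\bar Y-\bar Z\beta_0)$. All our tests have this form, and all our lower bounds apply to such tests. This transfers Theorems 1–4.

**Part (i).** We have $\bar M\bar Z=\bar M\bar u$, where $\bar u=(u,-\sqrt p\,\theta)$. Also,
$$\sum_i\bar M_{ii}E\bar u_i^2\ge\frac{\operatorname{tr}G^{-1}}\kappa\ge\frac{n^2}{\kappa\operatorname{tr}G}\ge\frac n{2\kappa}.$$
Thus the argument of Section B.4 applies with $m=n$, $q=n+p$ and constant $2\kappa$.

**Part (ii).** Let $w=Z/\|Z\|$, and let $x_j$ be the columns of $X$. Set $b_j=1$ if $(x_j^\top w)^2$ exceeds the median of $\chi_1^2$, and $b_j=-1$ otherwise. Define
$$\Delta=p^{-1}\sum_jb_jx_jx_j^\top.$$
Given $Z$, the summands are independent, and
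$$E\Delta=a_*ww^\top,\qquad E\|\Delta-E\Delta\|_F^2\le3n^2/p=O(1).$$
Also $w^\top\Delta w\to a_*$ and $G\to2I$ in operator norm, both in probability.

Take $\Sigma=\operatorname{diag}(I_n,\,I_p+\lambda\operatorname{diag}(b_j))$ with $0<\lambda\le1/4$. Then
$$U(\Sigma-I)U^\top=\lambda G^{-1/2}\Delta G^{-1/2}.$$
Its Frobenius norm is $\lambda\,O_P(1)$. In the augmented model,
$$v^\top(\Sigma-I)v=\lambda\,\frac{Z^\top G^{-1}\Delta G^{-1}Z}{Z^\top G^{-1}Z}\longrightarrow\frac{\lambda a_*}2$$
in probability. For a sufficiently small constant $\lambda$, Lemma 3 applies with probability at least $1-\eta$. $\square$

### B.7 Proof of Theorem 8

The proof of Theorem 1(i) uses only log-concavity and the inequality $E\varepsilon^\top B\varepsilon\ge\operatorname{Var}(v^\top\varepsilon)$, which is (3.5). Under $N(0,\sigma^2I)$, the bound $E|\varepsilon^\top B\varepsilon|\le2\sigma^2K$ still holds, because (3.5) with $\Sigma=I$ gives $\operatorname{tr}B\ge1$.

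The lower bound in Section B.2 uses only Lemmas 1 and 2 and the convexity of $\mathcal C$. The bound on $K$ was proved for general cones in Section B.4. $\square$
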